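\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}{Example}

\newenvironment{txteq}
  {\begin{equation}\begin{minipage}[c]{0.85\textwidth}\em}
  {\end{minipage}\end{equation}\ignorespacesafterend}

\newcommand{\sm}{\smallsetminus}
\newcommand{\sub}{\subseteq}
\newcommand{\es}{\emptyset}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\TV}{(T,\mathcal V)}
\newcommand{\pt}[1]{\langle #1\rangle}
\def\td{tree-decom\-po\-si\-tion}

\title{Canonical \td s of finite graphs\\ in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
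\maketitle

\begin{abstract}
We show that, for every fixed~$k$, a canonical \td\ that efficiently distinguishes all the $k$-blocks of a graph and all its tangles of order at most~$k$ can be computed in linear time. For graphs with $n$ vertices and $m$ edges our algorithm takes time $k^{O(k^2)}n+O(m)$; the previous bound, for tangles, was~$n^{O(k)}$. A second algorithm computes the same decomposition, and locates the tangles in it, in time $2^{O(k)}n^{O(1)}$. In particular, whether a graph has branch-width at least~$k$ can be decided within this time.
\end{abstract}

\section{Introduction}

A \emph{tangle of order~$k$} in a graph~$G$ declares one side of every separation of order less than~$k$ to be small, in such a way that no three small sides cover~$G$. A~\emph{$k$-block} is a maximal set of at least $k$ vertices that lies within one side of every such separation. Both are candidates for the role of the `$k$-connected components' of~$G$, and both are examples of \emph{$k$-profiles}.

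Building on \cite{GMX} and~\cite{confing}, Carmesin, Diestel, Hamann and Hundertmark~\cite{CDHH} proved that every graph has a \td\ of adhesion~$<k$ that distinguishes all its $k$-profiles efficiently and is \emph{canonical}: its construction commutes with graph isomorphisms. Their theorem has since been extended to robust profiles of different orders~\cite{DHL}, strengthened so as to display $k$-blocks as parts~\cite{CG}, and given a one-step proof for tangles~\cite{CK}.

How long does it take to find such a decomposition? The constructions just mentioned refer to all the separations of order~$<k$, which can have $n^{\Omega(k)}$ different separators. Grohe and Schweitzer~\cite{GS} showed that a canonical decomposition for the tangles of order at most~$k$ can be computed in time~$n^{O(k)}$, even for arbitrary connectivity functions. As far as we know, no algorithm with running time $f(k)\,n^{O(1)}$ has been available for graphs. The difficulty of finding separations in an isomorphism-invariant way within such a bound is discussed in~\cite{LPPS}.

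The best one can hope for is linear time. Hopcroft and Tarjan~\cite{HT} achieved this for the decomposition into $3$-connected components, and Aho, Hopcroft and Ullman \cite[Problem~5.30]{AHU} asked for an analogue for every~$k$. Korhonen~\cite{Korhonen} gave one answer, by computing a $k$-lean \td\ in time $k^{O(k^2)}n+O(m)$. But lean decompositions cannot be canonical: for $k=3$ they have to triangulate a cycle.

In this paper we show that the canonical decomposition theorem holds with this same running time. We define a canonical \td~$\cT_k(G)$ of adhesion~$<k$ that efficiently distinguishes all the $k$-profiles of~$G$ and all its tangles of order at most~$k$, and compute it in time $k^{O(k^2)}n+O(m)$ (Theorem~\ref{linear}). Its definition does not mention profiles: we take all the separations that pass a certain test, and call them \emph{stable}. What makes them easy to find is that, in \emph{any} \td\ of adhesion~$<k$, every stable separation is determined by how it divides a single part. We can therefore read them off Korhonen's decomposition, and none of the choices made by his algorithm affects the result.

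We then turn to the dependence on~$k$. In time $2^{O(k)}n^{O(1)}$ we can compute~$\cT_k(G)$, find out where the tangles live, and discard the separations that do not distinguish two tangles efficiently (Theorem~\ref{single}). This includes deciding whether $G$ has branch-width at least~$k$. That problem is NP-hard~\cite{ST}, and the best bound for it of which we are aware was $2^{O(k^2)}n^{O(1)}$, due to Korhonen and Oum~\cite{KO}.

Throughout, $G=(V,E)$ is a finite simple graph with $n\ge1$ vertices and $m$ edges, and $k\ge2$ is an integer. We write $N(C)$ for the set of neighbours of $C\sub V$ outside~$C$, and put $N[C]:=C\cup N(C)$. All our algorithms are deterministic, and running times refer to the word RAM.

\section{Separation systems}\label{sec_sep}

We use the terminology of~\cite{CDHH}, but it will be convenient to write separations as functions. We identify a separation $(A,B)$ of~$G$ with the map $s\colon V\to\{-1,0,1\}$ that is $1$ on $A\sm B$, is $0$ on $A\cap B$, and is $-1$ on $B\sm A$. A~map $s$ is thus a separation if and only if no edge joins a vertex of value~$1$ to one of value~$-1$. Put
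$$S(s):=A\cap B,\qquad K(s):=B\sm A,\qquad |s|:=|S(s)|.$$
The number $|s|$ is the \emph{order} of~$s$, and we think of $s$ as pointing to~$K(s)$. The inverse $(B,A)$ of~$s$ is~$-s$, and the usual partial ordering of separations is the pointwise one. The pointwise maximum $r\vee s$ and minimum $r\wedge s$ of two separations are separations; we read $-s\vee r$ as $(-s)\vee r$. For $C\sub V$ let $\pt C:=(V\sm C,N[C])$, so that $K(\pt C)=C$.

The \emph{weight} of~$s$ is the pair $w(s):=(|s|,|K(s)|)$. Weights are added coordinatewise and compared lexicographically. Counting vertex by vertex gives
\begin{equation}\label{modular}
w(r\vee s)+w(r\wedge s)=w(r)+w(s),
\end{equation}
and in particular the same equation for orders. Note also that
\begin{equation}\label{mono}
s<s'\ \text{ and }\ |s'|\le|s|\quad\Rightarrow\quad w(s')<w(s).
\end{equation}

\begin{lem}\label{lightest}
Every non-empty set of separations that is closed under $\vee$ and~$\wedge$ has a unique lightest element. This is the greatest of its elements of minimum order.
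\end{lem}

\begin{proof}
By~\eqref{modular}, the elements of minimum order are closed under~$\vee$. Now apply~\eqref{mono}.
\end{proof}

We shall apply this to sets of separations defined by upper and lower bounds on their values. The lightest element is then an extreme minimum vertex cut, which a maximum flow computation finds in polynomial time. In particular, if a partial map $\varphi$ from $V$ to $\{-1,0,1\}$ extends to a separation, it has a lightest extension, which we denote by~$\hat\varphi$. We call $\varphi$ \emph{feasible} if $\hat\varphi$ exists and has order~$<k$.

Let $C\sub V$, and let values be prescribed on~$N(C)$ and perhaps on some vertices of~$C$. A~\emph{filling} of~$C$ is a map $C\to\{-1,0,1\}$ that respects the prescribed values and leaves no edge at~$C$ with the values $1$ and~$-1$ at its ends. Weights and Lemma~\ref{lightest} carry over to fillings, and since weights are additive,
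\begin{txteq}\label{local}
$\hat\varphi|_C$ is the lightest filling of~$C$ for the values of $\hat\varphi$ on~$N(C)$ and those of $\varphi$ on~$C$.
\end{txteq}
A map \emph{breaks} a connected set~$C$ if it takes both the values $1$ and~$-1$ on~$N(C)$. Every filling of~$C$ then has a zero. If $C$ is not broken and has no prescribed vertices, its lightest filling is constant: it is $-1$ if this value occurs on~$N(C)$, and $1$ otherwise.

A \emph{$k$-profile} is a set $P$ of separations of order~$<k$ that contains exactly one of $s$ and~$-s$ whenever $|s|<k$, and which contains a separation of order~$<k$ whenever this lies below an element of~$P$ or has the form $r\vee s$ with $r,s\in P$. Note that $P$ contains no $s\ge0$, since then $-s\le s$. A~\emph{$k$-tangle}, or tangle of order~$k$, is a $k$-profile without three elements $(A_i,B_i)$ such that $G[A_1]\cup G[A_2]\cup G[A_3]=G$. We identify a $k$-block $b$ with the $k$-profile of all $(A,B)$ of order~$<k$ with $b\sub B$. A~separation $s$ \emph{distinguishes} two profiles, possibly of different orders, if one contains~$s$ and the other~$-s$. It does so \emph{efficiently} if no separation of smaller order distinguishes them. A~\td\ distinguishes a set of profiles efficiently if every two of them that can be distinguished at all are distinguished efficiently by a separation induced by one of its edges.

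Two vertex sets \emph{touch} if they meet or are joined by an edge. Call a set $\cK$ of non-empty connected proper subsets of~$V$ \emph{nested} if every two of its elements that touch are comparable under inclusion. Inclusion then makes $\cK\cup\{V\}$ into a tree with root~$V$.

\begin{lem}\label{treedec}
Let $\cK$ be nested. Assign to each node $K$ of this tree the set of those vertices of $N[K]$ that lie in no child of~$K$. This defines a \td\ of~$G$ in which the edge from $K\in\cK$ to its parent induces~$\pm\pt K$.
\end{lem}

\begin{proof}
Let $K_v$ be the smallest node containing the vertex~$v$. Then $v$ is assigned to~$K_v$, and otherwise precisely to the nodes $K$ with $v\in N(K)$. Such a $K$ touches~$K_v$, so $K\subsetneq K_v$, and $v$ is also a neighbour of every node strictly between the two. The nodes to which $v$ is assigned thus form a subtree. If $uv$ is an edge then $K_u\sub K_v$, say, and both $u$ and~$v$ are assigned to~$K_u$. Finally, the parts at $K$ and its descendants have union~$N[K]$, while the other parts have union~$V\sm K$.
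\end{proof}

\section{Stable separations}\label{sec_stable}

If $s$ distinguishes two profiles efficiently, no separation $r$ of order~$<k$ can cut a side of~$s$ into two corners of smaller order: one of these corners would do the job of~$s$. Conditions of this kind go back to~\cite{GMX}. They underlie the entanglements of Carmesin and Kurkofka~\cite{CK} and the doubly well-linked separations of Korhonen~\cite{Korhonen}. Separations satisfying them can still cross, so that one has to choose between them. In the following variant we use weights to break the ties, and there will be nothing left to choose.

Call a separation $s$ \emph{tight} if each of $K(s)$ and $K(-s)$ contains a component of $G-S(s)$ whose neighbourhood is all of~$S(s)$.

\begin{defi}
A tight separation $s$ of order~$<k$ is \emph{stable} if $K(s)$ is connected and every separation $r$ of order~$<k$ satisfies the following:
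\begin{enumerate}[(S1)]\itemsep=0pt
\item $w(s\vee r)\ge w(s)$ or $w(s\vee -r)\ge w(s)$;
\item if $|{-s}\vee -r|<|s|$, then $w(-s\vee r)\ge w(s)$.
\end{enumerate}
\end{defi}

If $s$ is stable then $s=\pt{K(s)}$, and
\begin{equation}\label{weak}
\max\{\,|q\vee r|,\,|q\vee -r|\,\}\ge|s|\qquad\text{for $q\in\{s,-s\}$ and $|r|<k$.}
\end{equation}

\begin{ex}
Let $G$ consist of three long independent paths of equal length between two vertices, and let $C$ be the interior of one of them. For $k=3$ the separation $\pt C$ is stable. For $k=4$ it is not, since a separation $r$ that cuts each path once violates~(S1).
\end{ex}

Let us show first that there are enough stable separations.

\begin{lem}\label{enough}
Let each of $P$ and $Q$ be a $k$-profile or a tangle of order at most~$k$. Then every separation $s$ of minimum weight among those distinguishing $P$ from~$Q$ is stable.
\end{lem}

\begin{proof}
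Assume that $s\in P$ and $-s\in Q$, and let $(q,R)$ be either $(s,P)$ or $(-s,Q)$. Both profiles orient all the separations of order at most~$|s|$. If $q'\in R$ satisfies $q'\ge q$ and $|q'|\le|s|$, then $-q'\le-q$ lies in the other profile. Hence
\begin{equation}\label{heavier}
w(q')\ge w(s)\quad\text{for all $q'\in R$ with $q'\ge q$.}
\end{equation}

There is a component $C$ of $G[K(q)]$ with $\pt C\in R$. For otherwise we could join the separations $-\pt C\in R$ to~$q$ one by one. This never changes the separator, so we would stay in~$R$ and end with a separation~$\ge0$. As $\pt C\ge q$, we have $N(C)=S(s)$ by~\eqref{heavier}. Thus $s$ is tight. For $q=s$ we even have $\pt C=s$, by \eqref{mono} and~\eqref{heavier}, so $K(s)$ is connected.

Now suppose that $r$ violates (S1) or~(S2); take $q=s$ in the first case and $q=-s$ in the second. Then both $q\vee r$ and $q\vee-r$ are lighter than~$s$, so by~\eqref{heavier} their inverses lie in~$R$. If $R$ is a $k$-profile this is impossible, because $R$ contains $q$ and one of $r$ and~$-r$. If $R$ is a tangle, write $q=(A,B)$ and $r=(A',B')$. Then $R$ has the small sides $A$, $B\cap A'$ and~$B\cap B'$, which cover~$G$, again a contradiction.
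\end{proof}

The next proof is a corner count in the manner of~\cite{CK}.

\begin{lem}\label{nested}
The set $\cK_k(G)$ of all sets $K(s)$ with $s$ stable is nested.
\end{lem}

\begin{proof}
Suppose that $r$ and $s$ are stable, with $|s|\le|r|$, and that $K(r)$ and $K(s)$ touch but are incomparable. Consider the corners
$$\alpha:=s\vee r,\qquad \beta:=s\vee-r,\qquad \gamma:=-s\vee r,\qquad \delta:=-s\vee-r.$$
By~\eqref{modular} we have $|\alpha|+|\delta|=|\beta|+|\gamma|=|r|+|s|$. Our assumptions imply that $K(\alpha)$ and $K(\beta)$ are proper subsets of~$K(s)$, and that $K(\alpha)$ and $K(\gamma)$ are proper subsets of~$K(r)$. So (S1) and~\eqref{mono} give
$$\max\{|\alpha|,|\beta|\}>|s|\qquad\text{and}\qquad\max\{|\alpha|,|\gamma|\}>|r|.$$

Suppose that $|\delta|\ge|s|$. Then $|\alpha|\le|r|$, so $|\gamma|>|r|$, and hence $|\beta|<|s|\le|r|$. Applying \eqref{weak} to the stable separation~$r$ we obtain $|\delta|\ge|r|$, and hence $|\alpha|\le|s|$. This contradicts the first of the inequalities displayed above.

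Thus $|\delta|<|s|\le|r|$, and (S2) yields $w(\gamma)\ge w(s)$ and $w(\beta)\ge w(r)$. As $|\beta|+|\gamma|=|r|+|s|$, the orders agree in both these inequalities. But then
$$|K(r)|>|K(\gamma)|\ge|K(s)|>|K(\beta)|\ge|K(r)|,$$
a contradiction.
\end{proof}

Let $\cT_k(G)$ be the \td\ that Lemma~\ref{treedec} associates with~$\cK_k(G)$. Since isomorphisms preserve stability, we have shown the following.

\begin{cor}\label{exists}
The \td\ $\cT_k(G)$ is canonical, has adhesion~$<k$, and efficiently distinguishes the $k$-profiles of~$G$ and its tangles of order at most~$k$.\qed
\end{cor}

To compute $\cT_k(G)$ we have to be able to recognize stable separations, and we have to know where to look for them. Our next two lemmas deal with these questions.

\begin{lem}\label{test}
Let $s$ be a tight separation of order~$<k$ with $K(s)$ connected. If {\rm(S1)} and {\rm(S2)} hold for $r=\hat\rho$ whenever $\rho\colon S(s)\to\{-1,0,1\}$ is feasible, then $s$ is stable.
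\end{lem}

\begin{proof}
Let $|r|<k$, and let $\rho$ be the restriction of~$r$ to $S:=S(s)$. By~\eqref{local}, $\hat\rho$~is no heavier than~$r$ on~$K(s)$, and no heavier on~$K(-s)$. Each corner $\pm s\vee\pm r$ equals~$1$ on one of these two sets, equals $\pm r$ on the other, and is determined by~$\rho$ on~$S$. Replacing $r$ with~$\hat\rho$ therefore increases neither the order of any corner nor the weight of $-s\vee r$. So if $r$ violates~(S2), then so does~$\hat\rho$.

Suppose now that $r$ violates~(S1). If $\rho$ takes both the values $\pm1$, then $s\vee\hat\rho$ and $s\vee-\hat\rho$ differ from~$s$, so $\hat\rho$ violates~(S1) by~\eqref{mono}. If not, we may assume that $\rho\ge0$. Then $s\vee-r$ vanishes on~$S$. As its order is at most~$|S|$, there is no zero of~$r$ in~$K(s)$, so $r$ is constant there. If this constant is~$1$, then $s\vee-r=s$. If it is~$-1$, then $r$ vanishes on $S=N(K(s))$, and $s\vee r=s$. In either case $r$ satisfies~(S1) after all.
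\end{proof}

\begin{lem}\label{pin}
Let $\TV$ be any \td\ of~$G$ of adhesion~$<k$, and let $s$ be stable. Then there is a part $V_t$ meeting~$K(s)$ such that $s$ is the lightest extension of~$s|_{V_t}$.
\end{lem}

\begin{proof}
Let $S:=S(s)$. By a \emph{branch} at a node $t$ we mean a separation $(U,W)$ induced by an edge at~$t$, where $W$ is the side of~$t$. Direct every edge of~$T$ towards the side that contains more vertices of~$S$, if there is one. Some node~$t$ has no outgoing edge, so that
\begin{equation}\label{centre}
|S\sm W|\le|S\sm U|\quad\text{for every branch $(U,W)$ at~$t$.}
\end{equation}
If $V_t$ misses the connected set~$K(s)$, then $K(s)\sub U\sm W$ for some branch. Then $S\sub U$, and hence $S\sub U\cap W$ by~\eqref{centre}. So the next part in the direction of~$K(s)$ contains~$S$, and its node satisfies~\eqref{centre} trivially. Moving on in this way, we may assume that $V_t$ meets~$K(s)$.

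Suppose that $s$ is not the lightest extension of~$s|_{V_t}$. By~\eqref{local} there are a branch $r=(U,W)$ at~$t$ and a separation $s'$ lighter than~$s$ that agrees with~$s$ on~$W$. By~\eqref{modular}, one of $s\vee s'$ and $s\wedge s'$ is lighter than~$s$ too. So we may assume that either $s'>s$, or $s'<s$ and hence $|s'|<|s|$ by~\eqref{mono}. Put $(q,q'):=(s,s')$ in the first case and $(q,q'):=(-s,-s')$ in the second; then $q'>q$. Let
$$a:=|S\sm W|,\qquad a':=|S(q')\sm W|,\qquad c:=|S\sm U|,\qquad z:=|S\cap U\cap W|.$$
Then $|s|=a+c+z$ and $a'\le a\le c$, with $a'<a$ in the second case.

If $a=0$, we are in the first case and $S(s')=S$. Then $s'$ is constant on~$K(s)$, with value~$-1$ since $K(s)$ meets~$V_t$. This contradicts $s'>s$. Hence $c\ge a>0$.

Let $x:=|K(q)\cap S(r)|$. The corners $q\vee r$ and $q\vee-r$ have orders $c+z+x$ and $a+z+x$, so $x\ge a$ by~\eqref{weak}. Therefore $r':=r\wedge q'$ has order $a'+|r|-x\le|r|<k$. Let us compute its corners with~$q$. The first is $q\vee r'=q'$, of order $a'+c+z$. The second, $q\vee-r'$, has no zero in $W\sm U$, has $z$ zeros in $U\cap W$, and vanishes in $U\sm W$ only where $q$ or~$q'$ does. Its order is thus at most $z+a+a'\le a'+c+z$, and it differs from~$q$ because $c>0$.

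In the first case both corners are lighter than~$s$, by~\eqref{mono}, which contradicts~(S1). In the second case both have order less than~$|s|$, which contradicts~\eqref{weak}.
\end{proof}

\section{Solid \td s and linear time}\label{sec_linear}

Lemma~\ref{pin} is useful if the parts of $\TV$ can be divided in only a few ways. Call a set $X\sub V$ \emph{solid} if every separation $(A,B)$ of order~$<k$ satisfies
$$\min\{\,|A\cap X|,\,|B\cap X|\,\}\le|A\cap B|.$$
The parts of a $k$-lean \td\ are solid by definition, so the main result of~\cite{Korhonen} contains the following.

\begin{thm}\label{lean} {\rm\cite{Korhonen}}
A \td\ of~$G$ of adhesion~$<k$ whose parts are all solid can be computed in time $k^{O(k^2)}n+O(m)$.
\end{thm}

Fix such a decomposition $\TV$ for this section. Contracting edges of~$T$, we may assume that no part contains an adjacent part. Then $T$ has at most $n$ nodes, and the sizes of the parts sum to at most~$kn$. Applying solidity to~$\pt D$ we obtain:
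\begin{txteq}\label{solid}
If $D\sub V$ meets $V_t$, and $N(D)$ is a subset of~$V_t$ of size~$<k$, then $V_t\sub N[D]$.
\end{txteq}

We shall find the stable separations by dynamic programming along~$T$. This technique was introduced for decompositions of this kind in~\cite{bisection}; our task is to spend only constant time on each candidate, however large its part may be.

The components of $G-V_t$ will be called the \emph{flaps} at~$t$.

\begin{lem}\label{flaps}
\begin{enumerate}[\rm(i)]\itemsep=0pt
\item For every oriented edge $(u,t)$ of~$T$, the set $V_t\sm V_u$ lies in one component $C(u,t)$ of $G-(V_u\cap V_t)$. This component has neighbourhood $V_u\cap V_t$. It consists of $V_t\sm V_u$ and the flaps at~$t$ whose neighbourhood is not contained in~$V_u$.
\item The flaps at a node $t_0$ are the sets $C(u,t)$ for which $(u,t)$ points away from~$t_0$ and $V_u\cap V_t\sub V_{t_0}$. Each flap arises from exactly one such edge.
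\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply \eqref{solid} to a component of $G-(V_u\cap V_t)$ that meets~$V_t$. This gives the first two assertions, and the third follows from them.

(ii) By~(i), every such set $C(u,t)$ is a flap at~$t_0$, and $t$ is the node nearest to~$t_0$ whose part meets it. Conversely, given a flap $C$ at~$t_0$, let $t$ be the node nearest to~$t_0$ whose part meets~$C$, and let $u$ be its neighbour towards~$t_0$. Then $C$ meets only parts on the side of~$t$, while $N(C)\sub V_{t_0}$. Hence $N(C)\sub V_u\cap V_t$, and $C=C(u,t)$.
\end{proof}

Let $H_t$ be the \emph{torso} at~$t$, the graph obtained from $G[V_t]$ by making each adhesion set at~$t$ complete. By Lemma~\ref{flaps}, two vertices of~$V_t$ are adjacent in~$H_t$ if and only if they are adjacent in~$G$ or are neighbours of a common flap.

A \emph{pattern} at~$t$ is a separation of $G[V_t]$ of order~$<k$ that breaks fewer than $k$ flaps at~$t$. Every separation of~$G$ of order~$<k$ restricts to a pattern. For $X\sub V_t$ we define a set $\Sigma(t,X)$ of patterns that are `close to~$X$'. If $|V_t|<k$, it consists of all the patterns at~$t$. Otherwise it consists of the patterns $\sigma$ for which there is a sign $\varepsilon\in\{1,-1\}$ such that
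\begin{itemize}\itemsep=0pt
\item the set $M:=\{\,v\in V_t:\sigma(v)\ne-\varepsilon\,\}$ has fewer than $k$ elements;
\item every vertex of value $\varepsilon$ has degree at most $k^2$ in~$H_t$;
\item every $v\in M$ is reached from~$X$ by a (possibly trivial) path in~$H_t$ whose vertices other than~$v$ all have value~$\varepsilon$.
\end{itemize}
We call $-\varepsilon$ the \emph{default} value of~$\sigma$, and store only $\varepsilon$ and~$\sigma|_M$. The vertices of~$M$ can be ordered so that each lies in~$X$ or is adjacent to an earlier vertex of degree at most~$k^2$. Hence if $|X|\le k^2$, there are only $k^{O(k)}$ possibilities for~$\sigma$.

\begin{lem}\label{close}
Let $s$ be a separation of order~$<k$, and let $t\in T$.
\begin{enumerate}[\rm(i)]\itemsep=0pt
\item Let $X\sub V_t$. If $s=\hat\varphi$, and every vertex in the domain of~$\varphi$ lies in~$X$ or in a flap $C$ at~$t$ with $N(C)\sub X$, then $s|_{V_t}\in\Sigma(t,X)$.
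\item If $s$ is tight, then $s|_{V_t}\in\Sigma(t,X)$ for some $X\sub V_t$ that is a singleton or an adhesion set at~$t$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $|V_t|\ge k$. As $V_t$ is solid, we can choose $\varepsilon$ so that $|M|<k$. Let $Z$ be the set of vertices of value~$\varepsilon$ in~$V_t$. If $v\in Z$ has a neighbour in $H_t-M$, the two are neighbours of a common broken flap. Hence $v$ has degree at most $k+(k-1)^2\le k^2$ in~$H_t$.

For a component $Z'$ of $H_t[Z]$, let $D(Z')$ be the union of $Z'$ and the flaps with a neighbour in~$Z'$. These sets are disjoint and connected in~$G$, and their neighbourhoods lie in $V_t\sm Z$. Each of them contains a zero of~$s$. For otherwise $s$ would equal $\varepsilon$ on $D(Z')$ and $0$ on its neighbourhood, and \eqref{solid} would give $V_t=M$.

(i) If some $Z'$ misses~$X$, then $D(Z')$ misses the domain of~$\varphi$. Changing $s$ to~$-\varepsilon$ on $D(Z')$ then yields an extension of~$\varphi$ of smaller order, a contradiction. Similarly, a zero $v\in V_t\sm X$ must have a neighbour in~$Z$ in~$H_t$, since otherwise we could change $s$ to~$-\varepsilon$ on~$v$ and on all the flaps adjacent to it. So the required paths exist.

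(ii) Let $F$ be a component of $G-S(s)$ of value~$\varepsilon$ with $N(F)=S(s)$. If $Z=\es$, then $F$ lies in a flap~$C$. Then $M\sub N(C)$, and $N(C)$ is contained in an adhesion set $X$ at~$t$. Otherwise consider any component~$Z'$. A~zero in $D(Z')$ has a neighbour in~$F$. Since no neighbour of the set $D(Z')$ has value~$\varepsilon$, it follows that $F\sub D(Z')$. Hence $Z'$ is the only component of $H_t[Z]$. Moreover, every zero in~$V_t$ has a neighbour in $F\sub D(Z')$, and is therefore adjacent to~$Z$ in~$H_t$. We may thus take $X=\{v\}$ for any $v\in Z$.
\end{proof}

Let us number the vertices of~$G$ from $1$ to~$n$.

\begin{lem}\label{list}
Given $\TV$, we can compute in time $k^{O(k)}n+O(m)$ a list, possibly with repetitions, of the triples $(S(s),|K(s)|,\min K(s))$ of all the stable separations~$s$.
\end{lem}

\begin{proof}
We shall repeatedly need the sum or the minimum of a list of numbers with at most $p=k^{O(k)}$ specified entries omitted. Once we have stored the total of the list and its $p+1$ least entries, this takes time~$k^{O(k)}$. We refer to this as \emph{omission}.

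\medskip\noindent\emph{Preparation.}
Root~$T$, and assign every edge of~$G$ to the part nearest to the root that contains it. Together with a radix sort of the edges and of the pairs in adhesion sets, this yields all the torsos, with the edges of~$G$ marked, in time $k^{O(1)}n+O(m)$.

A \emph{bundle} at~$t$ is the set of all flaps at~$t$ with a given neighbourhood~$Y$. The \emph{record} of a set of flaps consists of the size and the least vertex of their union, and the names of $k$ of the flaps, or of all if there are fewer. The name of a flap is its oriented edge from Lemma~\ref{flaps}\,(ii).

To compute the records of the bundles, consider for each oriented edge $(u,t)$ and each $Y\sub V_u\cap V_t$ the set $\cB(u,t,Y)$ of flaps at~$u$ that lie on the side of~$t$ and have neighbourhood~$Y$. By Lemma~\ref{flaps}, this is the disjoint union of the sets $\cB(t,t',Y)$ with $t'\ne u$, together with $C(u,t)$ if $Y=V_u\cap V_t$. And $C(u,t)$ consists of $V_t\sm V_u$ and of the flaps in the sets $\cB(t,t',Y')$ with $t'\ne u$ and $Y'\not\sub V_u$. We identify equal sets~$Y$ by a radix sort, and evaluate this recursion in two sweeps. The first, from the leaves up, treats the edges pointing away from the root. The second, from the root down, treats the others. When it reaches~$t$, the records of all the $\cB(t,t',Y)$ are known. From these we obtain the records of the bundles at~$t$ and, by omission, those for each child~$u$. (For the names it suffices to keep $k+1$ non-empty records for each~$Y$.) All this takes time~$k^{O(k)}n$.

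\medskip\noindent\emph{The candidates.}
A \emph{region} is a pair $(C,t)$ where either $C=C(u,t)$ for an oriented edge $(u,t)$, or $C=V$. So $C$ consists of $V_t\sm N(C)$ and of the flaps in all but at most $2^k$ bundles at~$t$. We treat the regions in order of increasing~$|C|$.

For each $C=C(u,t)$ and each $\tau\colon N(C)\to\{-1,0,1\}$ we shall either define a filling $f(C,\tau)$ of~$C$ for~$\tau$ or leave it undefined, in such a way that
\begin{equation}\label{inv1}
f(C,\tau)=\hat\tau|_C\quad\text{whenever $\tau$ is feasible.}
\end{equation}
The \emph{completion} of a pattern $\sigma$ in a region $(C,t)$ is the map on~$C$ that agrees with $\sigma$ on $V_t\cap C$ and with $f(D,\sigma|_{N(D)})$ on every flap $D\sub C$ at~$t$. It is undefined if one of these fillings is undefined, or if it would have $k$ or more zeros. Of a completion we store only its pattern, its zeros, its weight, and its least vertex of value~$-1$ if there is one.

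Let $f(C,\tau)$ be a lightest completion of a pattern in $\Sigma(t,N(C))$ that extends~$\tau$, if there is any. All these completions are fillings for~$\tau$. If $\tau$ is feasible, then $\hat\tau|_{V_t}$ is among the patterns considered, by Lemma~\ref{close}\,(i). Its completion is $\hat\tau|_C$, by \eqref{local} and induction. This proves~\eqref{inv1}.

In the regions $(V,t)$ we complete all the patterns in $\Sigma(t,X)$ that take the value~$-1$, for all singletons $X\sub V_t$ and all adhesion sets $X$ at~$t$. The resulting $k^{O(k)}n$ separations are our \emph{candidates}. By Lemmas \ref{pin} and~\ref{close}\,(ii), with \eqref{local} and~\eqref{inv1}, every stable separation is a candidate. For each candidate we fix a vertex $v\in V_t$ of value~$-1$.

\medskip\noindent\emph{The corners.}
Let $f$ be one of the completions formed above, of a pattern $\sigma$ in a region $(C,t)$. Let $\rho$ assign values to the vertices of~$N(C)$ and to the zeros of~$f$; if $f$ is a candidate, it may also assign a value to~$v$. For all such $f$ and~$\rho$ we shall either define a filling $g(f,\rho)$ of~$C$ for~$\rho$ or leave it undefined, in such a way that
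\begin{equation}\label{inv2}
g(f,\rho)=\hat\rho|_C\quad\text{whenever $\rho$ is feasible.}
\end{equation}
Of $g=g(f,\rho)$ we store only the nine numbers $|f^{-1}(i)\cap g^{-1}(j)|$, which we call its \emph{counts}. They determine the weight of~$g$.

Let $X$ consist of $N(C)$, the zeros of~$\sigma$, the neighbourhoods of the flaps broken by~$\sigma$, and $v$ if applicable. Then $|X|\le k^2$. For each $\sigma'\in\Sigma(t,X)$ compatible with~$\rho$, consider the map on~$C$ that agrees with $\sigma'$ on $V_t\cap C$ and with $g(f|_D,\,\sigma'|_{N(D)}\cup\rho|_D)$ on every flap $D\sub C$, provided that all these are defined. Each such map is a filling for~$\rho$; let $g(f,\rho)$ be a lightest one.

If $\sigma$ does not break~$D$, then $\sigma|_{N(D)}$ is feasible, as it can be extended by a constant. So $f|_D$ is constant and non-zero, by~\eqref{inv1}. Hence Lemma~\ref{close}\,(i) applies to $X$ and any feasible~$\rho$, and \eqref{inv2} follows from \eqref{local} and induction as before.

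\medskip\noindent\emph{The cost.}
We have considered $k^{O(k)}n$ combinations of a region with $\sigma$, $\rho$ and~$\sigma'$. Let us check that each can be evaluated in time~$k^{O(k)}$; a single completion is evaluated in the same way. Call a bundle at~$t$ \emph{exceptional} if $|V_t|<k$, or if its neighbourhood
\begin{itemize}\itemsep=0pt
\item contains a vertex at which $\sigma$ or $\sigma'$ takes the negative of its default value; or
\item is contained in $N(C)$, in the zero set of~$\sigma$, or in the zero set of~$\sigma'$.
\end{itemize}
A neighbourhood of the first kind is a clique of size~$<k$ in~$H_t$ through one of at most $2k$ vertices of degree at most~$k^2$. So there are only $k^{O(k)}$ exceptional bundles, and we treat them one by one. If the flaps of such a bundle are broken by $\sigma$ or~$\sigma'$, there are fewer than $k$ of them, and we look up their stored data by name. If not, both maps have known constant values on the bundle, and its record suffices. On all the other bundles, and on all but at most $2k$ vertices of $V_t\cap C$, both maps take their default values. The contribution of these vertices is obtained by omission.

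The records also tell us how many flaps a proposed pattern breaks, so the sets $\Sigma(t,X)$ can be listed in time~$k^{O(k)}$ each. It remains to find the record of a bundle from its neighbourhood. The sets we need to look up do not depend on the fillings computed. We can therefore generate them in advance, first for the patterns~$\sigma$ and then for the patterns~$\sigma'$, and match them with the bundles by radix sort.

\medskip\noindent\emph{The test.}
Let $s$ be a candidate, and $S:=S(s)$. By~\eqref{inv2}, a map $\rho$ on $S$ or $S\cup\{v\}$ is feasible if and only if $g(s,\rho)$ is defined and has order~$<k$, and in that case we know the counts of~$\hat\rho$.

If $\rho$ is $0$ on~$S$ and $-1$ at~$v$, then $K(\hat\rho)$ is the component of $G-S$ containing~$v$. Its size tells us whether $K(s)$ is connected. If $\rho$ is $-1$ on $Y\sub S$ and $0$ on $S\sm Y$, then $\hat\rho$ equals~$1$ precisely on the components of $G-S$ without a neighbour in~$Y$. By inclusion--exclusion over~$Y$ we learn how many vertices of~$K(s)$, and how many of~$K(-s)$, lie in components with neighbourhood~$S$. This tells us whether $s$ is tight. Finally, the counts determine the weights of all the corners $\pm s\vee\pm\hat\rho$. So we can decide by Lemma~\ref{test} whether $s$ is stable, in time~$k^{O(k)}$.
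\end{proof}

It remains to assemble the decomposition from this list.

\begin{thm}\label{linear}
Given $k$ and a graph~$G$, one can compute in time $k^{O(k^2)}n+O(m)$ a canonical \td\ of~$G$ of adhesion~$<k$ that efficiently distinguishes all its $k$-profiles, including its $k$-blocks, and all its tangles of order at most~$k$.
\end{thm}

\begin{proof}
By Corollary~\ref{exists} it suffices to compute~$\cT_k(G)$. Theorem~\ref{lean} and Lemma~\ref{list} give us $N(K)$, $|K|$ and $\min K$ for every $K\in\cK_k(G)$. By Lemma~\ref{nested}, the last two of these determine~$K$. We remove repetitions by a radix sort, and treat the sets $K$ in order of increasing size. We maintain the graph $G'$ obtained from~$G$ by contracting each maximal set treated so far to a single vertex.

When we reach~$K$, every set treated earlier that touches~$K$ is a subset of~$K$. So the vertices of $N(K)$ are still present in~$G'$, and the image of~$K$ is a component of $G'-N(K)$. We also know a vertex of this component. If no earlier set had the least vertex $\min K$, then no earlier set contains this vertex, and it is still present. Otherwise the last such set is a maximal one, and we take the vertex to which it was contracted.

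A search from this vertex finds the children of~$K$ and the vertices of~$K$ that lie in no child. The latter, together with~$N(K)$, form the part at~$K$. We delete the vertices found, with their edges, and insert a new vertex adjacent to~$N(K)$. What remains at the end gives the part at the root and the children of the root. Every edge that a search examines is deleted afterwards, and each $K$ creates fewer than $k$ edges. So this takes time $k^{O(k)}n+O(m)$.
\end{proof}

\section{Single-exponential time and essential separations}\label{sec_single}

If we allow a polynomial dependence on~$n$, we can do without solid parts. The weaker decomposition we shall use instead rests on important separators. Let $v$ and $z$ be non-adjacent vertices of a graph. A~minimal set $R$ of other vertices separating $v$ from~$z$ is \emph{important} if no such separating set of size at most~$|R|$ leaves $v$ in a component that properly contains the one in which $R$ leaves it. There are at most $4^k$ important separators of size at most~$k$, and they can be listed in time $4^kn^{O(1)}$ \cite{Marx,CLL}.

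\begin{lem}\label{important}
Given $Z\sub V$, we can compute in time $4^kn^{O(1)}$ a list $\cL(Z)$ of separations of order~$<k$, each $\le0$ on~$Z$, such that every tight separation $s$ of order~$<k$ that is $\le0$ on~$Z$ satisfies $s\le f$ for some $f\in\cL(Z)$.
\end{lem}

\begin{proof}
Add to~$G$ a vertex $z$ with neighbourhood~$Z$. For every $v\in V\sm Z$ and every important $v$--$z$ separator $R$ of size~$<k$, let $f$ be $0$ on~$R$, be $-1$ on the component of~$z$ left by~$R$, and be $1$ elsewhere. List the restrictions of these maps to~$V$.

Given $s$, put $s(z):=-1$. Choose a component $L$ of $G[K(-s)]$ with $N(L)=S(s)$, and a vertex $v\in L$. Among the $v$--$z$ separators that leave $v$ in a component $F\supseteq L$, of which $S(s)$ is one, choose $R$ of minimum size and, subject to this, with $F$ maximal. Then $R=N(F)$, and $R$ is important; let $f$ be its separation. As $f\wedge s$ equals~$1$ on~$L$, it vanishes on~$S(s)$. Hence $|f\vee s|\le|f|$ by~\eqref{modular}. Now $f\vee s$ equals $1$ on~$F$ and $-1$ at~$z$, so its separator is~$R$ by the choice of~$R$. It is therefore $-1$ on the whole component of~$z$. Thus $f\vee s=f$.
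\end{proof}

The proof of the next lemma uses the improvement step of Bellenbaum and Diestel~\cite{BD}, with the potential of Cygan et al.~\cite{CKLPPSW}.

\begin{lem}\label{weakdec}
In time $2^{O(k)}n^{O(1)}$ we can compute a \td\ $\TV$ of adhesion~$<k$ and, for every part with $|V_t|\ge3k$, a solid set $X_t\sub V_t$ of size~$3k$ with the following property. If $\cL_t$ denotes the union of the lists $\cL(Z)$ over all $k$-subsets $Z$ of~$X_t$, then every $(A,B)\in\cL_t$ satisfies $|A\cap V_t|<k$.
\end{lem}

\begin{proof}
Start with a single part. Given a decomposition, choose the sets $X_t$ arbitrarily and test the conditions; for solidity, compute the lightest extensions of the $3^{3k}$ maps on~$X_t$. If a test fails at~$t$, we have a separation $(A',B')$ of order~$<k$ such that both $A'\cap V_t$ and $B'\cap V_t$ are larger than its order. We show how to decrease $\Phi:=\sum_u\max\{|V_u|-2k,0\}$ in this case. As $\Phi\le n$ at the start, this will prove the lemma.

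Let $(A,B)$ be a separation of minimum order with $A'\cap V_t\sub A$ and $B'\cap V_t\sub B$, and put $S:=A\cap B$. By Menger's theorem, $G[B]$ contains disjoint paths $P_v$ from the vertices $v\in S$ to~$V_t$. The sets
$$V^A_u:=(V_u\sm B)\cup\{\,v\in S: P_v\text{ meets }V_u\,\}\qquad(u\in T)$$
form a \td\ of~$G[A]$. Since it arises from $\TV$ by contracting the paths $P_v$ and deleting the rest of~$B$, no part or adhesion set has grown. Moreover, $S\sub V^A_t$ and $|V^A_t|<|V_t|$. Define sets $V^B_u$ symmetrically on a second copy of~$T$, and join the two copies of~$t$ by an edge. This yields a \td\ of~$G$ of adhesion~$<k$.

We have $|V^A_u|+|V^B_u|\le|V_u|+2|S|<|V_u|+2k$. So if both copies of~$u$ contribute to~$\Phi$, they contribute less than $u$ did. Otherwise they contribute no more than $u$ did, and strictly less if $u=t$. Hence $\Phi$ has decreased. To keep the number of nodes at most~$n$, we contract edges of the tree as long as one part contains an adjacent part.
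\end{proof}

This decomposition will suffice to find the stable separations. Let us show that it also gives access to the tangles. Call a $k$-tangle $\theta$ \emph{centred} at $Y\sub V$ if $-\pt C\in\theta$ for every component $C$ of $G-Y$; in particular, $|N(C)|<k$. In a \td\ of adhesion~$<k$, the tangle $\theta$ directs all the edges of the tree towards one node~$t$, where we say it \emph{lives}. It is then centred at~$V_t$.

\begin{lem}\label{trace}
If a $k$-tangle $\theta$ is centred at~$Y$, then whether a separation $s$ of order~$<k$ lies in~$\theta$ depends only on~$s|_Y$.
\end{lem}

\begin{proof}
Turn $s$ into the lightest extension of~$s|_Y$, one component of $G-Y$ at a time. By~\eqref{local} the order never increases. If consecutive separations $(A,B)$ and $(A',B')$ differ only on the component~$C$, then $G[A]\cup G[B']\cup G[N[C]]=G$. So $\theta$ cannot contain both $(A,B)$ and $(B',A')$, nor, by symmetry, both their inverses.
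\end{proof}

Every solid set $X$ of size $3k$ defines a $k$-tangle $\theta_X$, which consists of the separations $(A,B)$ of order~$<k$ with $|A\cap X|<k$.

\begin{lem}\label{centres}
In the setting of Lemma~\ref{weakdec} we can compute, in time $2^{O(k)}n^{O(1)}$, a list of sets $Y$ of size~$<3k$ such that every $k$-tangle is either centred at one of them or is one of the tangles~$\theta_{X_t}$.
\end{lem}

\begin{proof}
List all the parts of size~$<3k$. For every other part $V_t$ and every $f=(A,B)\in\cL_t$, let $g$ be the lightest separation with $g\ge f$ that is $\le0$ on $B\cap V_t$, and list $Y:=(A\cap V_t)\cup S(g)$. As $|g|\le|f|$, we have $|Y|<2k$.

Consider a $k$-tangle $\theta$, living at~$t$ say. We may assume that $|V_t|\ge3k$ and $\theta\ne\theta_{X_t}$. By Lemma~\ref{enough} there is a tight $s\in\theta_{X_t}$ with $-s\in\theta$. Then $s\le f\le g$ for some $f\in\cL_t$ and the corresponding~$g$, so $-g\in\theta$. We show that $\theta$ is centred at the corresponding set~$Y$.

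Let $D$ be a component of $G-Y$; then $g$ is constant on~$D$. If its value is~$-1$, then $N(D)\sub S(g)$ and $-\pt D\le-g$, so $-\pt D\in\theta$. If its value is~$1$, then $D$ misses~$V_t$ and so lies in a component $C$ of $G-V_t$. Let $r:=-\pt C\in\theta$. The choice of~$g$ gives $|g\vee r|\ge|g|$, and hence $|g\wedge r|\le|r|<k$. Every neighbour of~$D$ lies in $C\cap S(g)$, or lies in $N(C)$ and has value $\ge0$ under~$g$. So $g\wedge r$ vanishes on~$N(D)$. Thus $|N(D)|<k$, and $-\pt D\le r$ lies in~$\theta$.
\end{proof}

Let us say that three separations $(A_i,B_i)$ \emph{cover~$E$} if every edge of~$G$ lies in some~$G[A_i]$. The branching in the following proof is that of Korhonen and Oum \cite[Section~3]{KO}.

\begin{lem}\label{cover}
Given maps $\sigma_1,\sigma_2,\sigma_3$ on a set $Y\sub V$, we can decide in time $2^{O(k)}n^{O(1)}$ whether they extend to three separations of order~$<k$ that cover~$E$.
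\end{lem}

\begin{proof}
We keep three vertex sets $R_i$, initially empty, and look for a solution whose $i$th separation is $\ge0$ on~$R_i$. Let $s_i$ be the lightest extension of~$\sigma_i$ with this property. If some $s_i$ does not exist or has order~$\ge k$, there is no solution. Otherwise, if the $s_i$ cover~$E$ we are done. If they do not, pick an uncovered edge, and try for each~$i$ to add its ends to~$R_i$. Since $s_i$ is $-1$ at one of these ends, this increases the order of~$s_i$, by Lemma~\ref{lightest}. So the search has depth at most~$3k$.
\end{proof}

Our last ingredient is the duality theorem of Robertson and Seymour~\cite{GMX}. Part~(ii) below is the Duality Lemma of \cite[Section~2]{GS}. It is stated there for tangles on the edge set, which for $k\ge3$ correspond to the tangles of~$G$; see~\cite{Grohe}.

\begin{thm}\label{duality} {\rm\cite{GMX}}
Let $k\ge3$.
\begin{enumerate}[\rm(i)]\itemsep=0pt
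\item No three elements of a $k$-tangle cover~$E$.
\item Let $\cS$ be a set of separations of order~$<k$ that is contained in no $k$-tangle. Then there is a tree with all degrees $1$ or~$3$, with a set $F(x,y)\sub E$ for each oriented edge $(x,y)$, such that:
\begin{itemize}\itemsep=0pt
\item $F(y,x)=E\sm F(x,y)$, and fewer than $k$ vertices are incident with edges in both these sets;
\item at every node $x$ of degree~$3$, the three sets $F(x,y)$ have union~$E$;
\item if $y$ is a leaf, then $|F(x,y)|\le1$ or $F(x,y)\sub E(G[A])$ for some $(A,B)\in\cS$.
\end{itemize}
\end{enumerate}
\end{thm}

As in \cite{OS,GS}, duality reduces the search for a tangle to the computation of a closure. By Lemma~\ref{trace}, we can compute this closure among the maps on~$Y$.

\begin{lem}\label{locate}
Let $k\ge3$. Given a set $\cS$ of at most $n$ separations of order~$<k$, we can decide in time $2^{O(k)}n^{O(1)}$ whether some $k$-tangle contains~$\cS$.
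\end{lem}

\begin{proof}
The tangles $\theta_{X_t}$ can be tested directly. For each set $Y$ from Lemma~\ref{centres} we mark some maps $Y\to\{-1,0,1\}$, as follows. First mark the restrictions of the elements of~$\cS$, and all maps $\le0$ with fewer than $k$ zeros. Then apply the following rule exhaustively: if $\sigma_1$ and $\sigma_2$ are marked, and $\sigma_1,\sigma_2,\sigma_3$ extend to separations of order~$<k$ that cover~$E$, mark~$-\sigma_3$. By Lemma~\ref{cover} this takes time $2^{O(k)}n^{O(1)}$. Say that $Y$ \emph{fails} if some map is marked along with its negative.

Suppose that a $k$-tangle $\theta\supseteq\cS$ is centred at~$Y$. By Lemma~\ref{trace}, Theorem~\ref{duality}\,(i) and induction, $\theta$ contains every separation of order~$<k$ whose restriction is marked. Since all marked maps are feasible, $Y$ does not fail.

It remains to show that if no $k$-tangle contains~$\cS$, then every $Y$ fails. Take a tree as in Theorem~\ref{duality}\,(ii). For each oriented edge choose a separation $s(x,y)$ of order~$<k$ whose first side contains the edges in $F(x,y)$ and whose second side contains those in $F(y,x)$. We claim that every separation $(A,B)$ of order~$<k$ with $F(y,x)\sub E(G[B])$ has a marked restriction, and prove this by induction on the size of the subtree on the side of~$y$.

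If $y$ is a leaf, then $F(x,y)\sub E(G[A'])$ for a separation $(A',B')$ that either lies in~$\cS$ or has $|A'|\le2$ and $B'=V$. Its restriction is marked, and two copies of it cover~$E$ together with $(B,A)$. If $y$ has two further neighbours $y_1$ and~$y_2$, then the restrictions of $s(y,y_1)$ and $s(y,y_2)$ are marked by induction, and these separations cover~$E$ together with $(B,A)$. This proves the claim. Applying it to both orientations of an edge, we find that the restrictions of $s(x,y)$ and of $-s(x,y)$ are both marked.
\end{proof}

Call a separation \emph{essential} if it distinguishes some two tangles efficiently.

\begin{thm}\label{single}
Given $k$ and a graph~$G$, one can compute in time $2^{O(k)}n^{O(1)}$
\begin{enumerate}[\rm(i)]\itemsep=0pt
\item the \td\ $\cT_k(G)$, and the set of its nodes at which a $k$-tangle lives;
\item a canonical \td\ of~$G$ of adhesion~$<k$ that efficiently distinguishes all its tangles of order at most~$k$ and induces only essential separations.
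\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemma~\ref{weakdec}. By Lemma~\ref{pin}, every stable separation $s$ is the lightest extension of its restriction to some part~$V_t$. If $|V_t|<3k$, there are $2^{O(k)}$ possible restrictions. Otherwise one of $s$ and~$-s$ is $\le0$ on $k$ vertices of~$X_t$, and hence lies below some $(A,B)\in\cL_t$. Then $s$ is constant on $V_t\sm A$, and $|A\cap V_t|<k$. We thus obtain $2^{O(k)}n^{O(1)}$ candidates in all, and test each by Lemma~\ref{test}. This yields $\cK_k(G)$ and~$\cT_k(G)$.

For each $j\le k$, consider the \td\ given by the sets $K\in\cK_k(G)$ with $|N(K)|<j$. By Lemma~\ref{enough}, it distinguishes the $j$-tangles efficiently. A~$j$-tangle lives at a node if and only if it contains the separations induced by the edges at this node, directed towards it. For $j\ge3$ we find the nodes where this happens by Lemma~\ref{locate}, with $j$ in place of~$k$. For $j\le2$ we find them directly, since the $1$-tangles correspond to the components of~$G$ and the $2$-tangles to its blocks with at least one edge~\cite{GMX}. The case $j=k$ completes the proof of~(i).

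A separation of order $j-1$ is essential if and only if it distinguishes two $j$-tangles efficiently. For a stable separation this means that its edge lies on a path between two of the nodes just found, all of whose edges induce separations of order~$j-1$. So we can determine the sets $K\in\cK_k(G)$ for which $\pt K$ is essential. By Lemmas \ref{treedec} and~\ref{enough}, they define a decomposition as in~(ii).
\end{proof}

For $k\ge3$, a graph has a $k$-tangle if and only if its branch-width is at least~$k$~\cite{GMX}. Hence:

\begin{cor}
For $k\ge3$, one can decide in time $2^{O(k)}n^{O(1)}$ whether a graph has branch-width at least~$k$.\qed
\end{cor}

We have not been able to combine our two running times into $2^{O(k)}(n+m)$, nor to locate the tangles in linear time. Note, however, that the factor $k^{O(k^2)}$ in Theorem~\ref{linear} comes only from Theorem~\ref{lean}: once any \td\ of adhesion~$<k$ with solid parts is known, we obtain the canonical decomposition in time $k^{O(k)}n+O(m)$. It would also be interesting to know whether Theorem~\ref{single} extends to the arbitrary connectivity functions of~\cite{GS}.

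\begin{thebibliography}{99}\small\itemsep=0pt

\bibitem{AHU} A.\,V. Aho, J.\,E. Hopcroft and J.\,D. Ullman, \emph{The Design and Analysis of Computer Algorithms}, Addison-Wesley, 1974.

\bibitem{BD} P. Bellenbaum and R. Diestel, Two short proofs concerning tree-decompositions, \emph{Combin. Probab. Comput.} 11 (2002).

\bibitem{CDHH} J. Carmesin, R. Diestel, M. Hamann and F. Hundertmark, Canonical tree-decompositions of finite graphs I. Existence and algorithms, \emph{J. Combin. Theory Ser.~B} 116 (2016); arXiv:1305.4668.

\bibitem{confing} J. Carmesin, R. Diestel, F. Hundertmark and M. Stein, Connectivity and tree structure in finite graphs, \emph{Combinatorica} 34 (2014).

\bibitem{CG} J. Carmesin and P. Gollin, Canonical tree-decompositions of a graph that display its $k$-blocks, \emph{J. Combin. Theory Ser.~B} 122 (2017).

\bibitem{CK} J. Carmesin and J. Kurkofka, Entanglements, \emph{J. Combin. Theory Ser.~B} 164 (2024).

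\bibitem{CLL} J. Chen, Y. Liu and S. Lu, An improved parameterized algorithm for the minimum node multiway cut problem, \emph{Algorithmica} 55 (2009).

\bibitem{CKLPPSW} M. Cygan, P. Komosa, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh and M. Wahlstr\"om, Randomized contractions meet lean decompositions, \emph{ACM Trans. Algorithms} 17 (2021).

\bibitem{bisection} M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk and S. Saurabh, Minimum bisection is fixed-parameter tractable, \emph{SIAM J. Comput.} 48 (2019).

\bibitem{DHL} R. Diestel, F. Hundertmark and S. Lemanczyk, Profiles of separations: in graphs, matroids and beyond, \emph{Combinatorica} 39 (2019).

\bibitem{Grohe} M. Grohe, Tangled up in blue (a survey on connectivity, decompositions, and tangles), arXiv:1605.06704.

\bibitem{GS} M. Grohe and P. Schweitzer, Computing with tangles, \emph{SIAM J. Discrete Math.} 30 (2016); arXiv:1503.00190.

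\bibitem{HT} J.\,E. Hopcroft and R.\,E. Tarjan, Dividing a graph into triconnected components, \emph{SIAM J. Comput.} 2 (1973).

\bibitem{Korhonen} T. Korhonen, Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more, \emph{Proc. STOC 2025}; arXiv:2411.02658.

\bibitem{KO} T. Korhonen and S. Oum, Branch-width of connectivity functions is fixed-parameter tractable, arXiv:2601.04756.

\bibitem{LPPS} D. Lokshtanov, M. Pilipczuk, M. Pilipczuk and S. Saurabh, Fixed-parameter tractability of Graph Isomorphism in graphs with an excluded minor, arXiv:2210.14638.

\bibitem{Marx} D. Marx, Parameterized graph separation problems, \emph{Theoret. Comput. Sci.} 351 (2006).

\bibitem{OS} S. Oum and P. Seymour, Testing branch-width, \emph{J. Combin. Theory Ser.~B} 97 (2007).

\bibitem{GMX} N. Robertson and P.\,D. Seymour, Graph minors. X. Obstructions to tree-decomposition, \emph{J. Combin. Theory Ser.~B} 52 (1991).

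\bibitem{ST} P.\,D. Seymour and R. Thomas, Call routing and the ratcatcher, \emph{Combinatorica} 14 (1994).

\end{thebibliography}
\end{document}
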